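\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{main-theorem*}{Main Theorem}
\newtheorem*{socle-theorem*}{Socle Theorem}
\newtheorem*{problem*}{Problem}
\newtheorem{maincorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\umod}{\operatorname{\underline{mod}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\uHom}{\operatorname{\underline{Hom}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\gldim}{\operatorname{gl.dim}}
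\newcommand{\repdim}{\operatorname{rep.dim}}
\newcommand{\findim}{\operatorname{fin.dim}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{The representation dimension of tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every tame finite-dimensional algebra over an
algebraically closed field has representation dimension at most three.
The proof rebuilds the algebra from its semisimple quotient, one socle
element at a time, and uses tameness to bound the ways in which each new
element can act on a module. Applying the main result, we show that tame
algebras have finite finitistic dimension and satisfy the
Auslander--Reiten conjecture, and that the stable module category of a
representation-infinite tame self-injective algebra has dimension one.
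\end{abstract}

\maketitle

\addtocounter{section}{-1}
\section{Introduction and the main result}\label{sec:intro}

We fix an algebraically closed field $K$. Algebras are
finite-dimensional, associative and unital $K$-algebras, and modules are
finite-dimensional right modules. We write $\mod A$ for the category of
modules over an algebra $A$, and $D=\Hom_K(-,K)$. For a module $M$, the
category $\add M$ consists of the direct summands of finite direct sums
of copies of $M$. We call $M$ a \emph{generator-cogenerator} if $\add M$
contains all projective and all injective modules.

An algebra is \emph{tame} if, in every dimension, finitely many
one-parameter families suffice to list its indecomposable modules (see
Section~\ref{sec:families}). We count the representation-finite algebras
as tame. By a theorem of Drozd \cite{Dr}, all remaining algebras are wild.

Auslander \cite{Au} proposed a homological measure for the distance of
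an algebra from finite representation type. The \emph{representation
dimension} $\repdim A$ is the least value of $\gldim\End_A(M)$, where
$M$ runs through the generator-cogenerators in $\mod A$. He showed that
$\repdim A\leq 2$ precisely when $A$ is representation-finite. Iyama
\cite{Iy} proved that the representation dimension is always finite, and
Rouquier \cite{Ro} that it takes arbitrarily large values on exterior
algebras. Oppermann \cite{O1} showed that every wild algebra has a
one-point extension of representation dimension at least four. The value
three is of particular interest, because Igusa and Todorov \cite{IT}
proved that an algebra with $\repdim A\leq 3$ has finite finitistic
dimension.

If the invariant measures what Auslander intended, then the
representation-infinite tame algebras should have the smallest value
available to them. This leads to the following well-known problem,
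stated for example in \cite{BHS}.

\begin{problem*}
Does every tame algebra have representation dimension at most three?
\end{problem*}

The bound has been established for many classes of algebras. These
include the hereditary algebras and the algebras with radical square
zero \cite{Au}, the torsionless-finite algebras \cite{R2}, the tilted and
quasi-tilted algebras \cite{APT,O2}, the special biserial algebras
\cite{EHIS}, and the self-injective algebras of Euclidean type
\cite{AST,BHS}. Results for some tame blocks of group algebras are given
in \cite{Ho}. The proofs use specific information on the algebras or on
their module categories, which is not available for an arbitrary tame
algebra. As far as we know, no uniform bound had been found for tame
algebras, and the problem was open even for blocks with generalized
quaternion defect groups.

We solve the problem in full.

\begin{main-theorem*}
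Let $A$ be a tame algebra over an algebraically closed field $K$. Then
there is a module $M$ in $\mod A$ with the following properties.
\begin{enumerate}[(i)]
\item The category $\add M$ contains $P$ and $\rad P$ for every
projective module $P$, and contains $E$ and $E/\soc E$ for every
injective module $E$.
\item $\gldim\End_A(M)\leq 3$.
\end{enumerate}
In particular, $\repdim A\leq 3$.
\end{main-theorem*}

Our strategy has parallels in the work of Erdmann and Skowro\'nski \cite{ES} on
\emph{algebras of generalized quaternion type}. These are the
indecomposable, representation-infinite, tame symmetric algebras whose
simple modules have period four. Two features of their classification in
the $2$-regular case resemble our argument. First, tameness enters through the
exclusion of a few small wild configurations, and these exclusions give
control over minimal resolutions \cite[Section~4]{ES}. Second, apart from
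one exceptional family, the algebras turn out to be special biserial
modulo the second socle, and the work consists in finding how the lowest
socle layers are attached \cite[Sections 9 and 10]{ES}. For
an arbitrary tame algebra, we attach one socle element at a
time, and exclude two wild configurations at each step. The outcome is
the following theorem. Its proof does not use the classification in
\cite{ES}.

\begin{socle-theorem*}
Let $A$ be a basic tame algebra with radical $J$, let $e_i,e_j$ be
primitive idempotents, and let $w$ be a non-zero element of $e_iJe_j$ with
$Jw=0=wJ$. For a module $Z$ over $B=A/Kw$, put
\[
 H(Z)=\{f(w)\mid f\in\Hom_B(e_iJ,Z)\}.
\]
Then $H$ has the following properties.
\begin{enumerate}[(i)]
\item $\dim_K H(Z)\leq 4$ for every indecomposable $B$-module $Z$.
\item For each $d$, there are only finitely many isomorphism classes of
indecomposable $B$-modules $Z$ with $\dim_KZ\leq d$ and $H(Z)\neq0$.
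\end{enumerate}
\end{socle-theorem*}

The second ingredient is Theorem~\ref{th:enlarge}. It shows that
finiteness conditions of exactly this kind allow a prescribed summand to
be added to a generator-cogenerator, while the global dimension of the
endomorphism algebra stays at most three.

Several of our tools are classical. The passage from a minimal ideal to a
subspace problem goes back to Nazarova and Roiter (see
\cite{GNRSV,R1}). The parameter count in Lemma~\ref{lem:count} is
standard (compare \cite{Pe}). The use of traces as approximations, in
Sections \ref{sec:enlarge} and \ref{sec:proof}, follows Auslander
\cite{Au} and Ringel \cite{R2}. The new step in
Section~\ref{sec:enlarge} is to form the trace after applying the
Auslander--Reiten translation of the endomorphism algebra.

Together with Auslander's theorem, the Main Theorem gives the exact value.

\begin{maincorollary}\label{cor:1}
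Every representation-infinite tame algebra has representation dimension
three. In particular, this holds for all algebras of generalized
quaternion type and, in characteristic $2$, for all blocks of group
algebras with dihedral, semidihedral or generalized quaternion defect
groups.
\end{maincorollary}

The \emph{finitistic dimension} $\findim A$ is the supremum of the finite
projective dimensions of modules in $\mod A$. It was conjectured to be
finite for all algebras. Statement (ii) below is the conjecture of
Auslander and Reiten \cite{AR}; for self-injective algebras it is known
as Tachikawa's second conjecture. Counterexamples to both conjectures
have recently been announced \cite{OA1,OA2}. The next corollary shows
that no counterexample is tame.

\begin{maincorollary}\label{cor:2}
Let $A$ be a tame algebra.
\begin{enumerate}[(i)]
\item The dimensions $\findim A$ and $\findim A^{\op}$ are finite.
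\item A module $X$ with $\Ext^n_A(X,X\oplus A)=0$ for all $n\geq1$ is
projective.
\end{enumerate}
\end{maincorollary}

Our last corollary concerns the dimension of a triangulated category in
the sense of Rouquier \cite{Ro}.

\begin{maincorollary}\label{cor:3}
Let $A$ be a representation-infinite tame self-injective algebra. Then
the stable module category $\umod A$ has dimension one.
\end{maincorollary}

Sections \ref{sec:gen} and \ref{sec:families} collect the facts we need
on generator-cogenerators and on families of modules. We prove the Socle
Theorem in Section~\ref{sec:socle}, and the enlargement theorem in
Section~\ref{sec:enlarge}. The two are combined in
Section~\ref{sec:proof} to prove the Main Theorem, and the corollaries
are derived in Section~\ref{sec:cor}. Unexplained notions can be found
in \cite{ASS}.

\section{Generator-cogenerators}\label{sec:gen}

Let $A$ be an algebra, $M$ a generator-cogenerator in $\mod A$, and
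$\Lambda=\End_A(M)$. For $X$ in $\mod A$ we write
\[
 \wt X=\Hom_A(M,X),
\]
which is a right $\Lambda$-module. Since $A$ lies in $\add M$, the left
$\Lambda$-module $M=\Hom_A(A,M)$ is projective, and the evaluation map
$\wt X\otimes_\Lambda M\to X$ is an isomorphism. Hence the functor
$X\mapsto\wt X$ is fully faithful, its left adjoint $-\otimes_\Lambda M$
is exact, and the unit of the adjunction is an isomorphism on every module
$\wt X$. The projective $\Lambda$-modules are, up to isomorphism, the
modules $\wt X$ with $X$ in $\add M$.

Let $\cG$ be a class of modules. A homomorphism $G\to X$ with $G\in\cG$
is a \emph{right $\cG$-approximation} if every homomorphism from a module
in $\cG$ to $X$ factors through it. A \emph{short $M$-resolution} of $X$
is an exact sequence
\[
 0\to M_1\to M_0\to X\to0
\]
with $M_0,M_1$ in $\add M$, in which $M_0\to X$ is a right
$\add M$-approximation.

The following lemma is due to Auslander \cite{Au}.

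\begin{lemma}\label{lem:auslander}
For a generator-cogenerator $M$, the following conditions are equivalent.
\begin{enumerate}[(i)]
\item $\gldim\Lambda\leq3$.
\item $\pd_\Lambda\wt X\leq1$ for every $X$ in $\mod A$.
\item Every $X$ in $\mod A$ has a short $M$-resolution.
\end{enumerate}
\end{lemma}

\begin{proof}
Every $A$-module is the kernel of a homomorphism between injective
modules, and these lie in $\add M$. So the modules $\wt X$ are exactly
the kernels of homomorphisms between projective $\Lambda$-modules. This
shows that (i) and (ii) are equivalent. The functors $\Hom_A(M,-)$ and
$-\otimes_\Lambda M$ interchange the short $M$-resolutions of $X$ and the
projective resolutions of $\wt X$ of length at most one. Hence (ii) and
(iii) are equivalent.
\end{proof}

A generator-cogenerator satisfying these conditions will be called a
\emph{$3$-generator}. By condition (i), $M$ is a $3$-generator of
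$\mod A$ if and only if $DM$ is a $3$-generator of $\mod A^{\op}$.

We also need some properties of the Auslander--Reiten translation
$\tau=D\Tr$ of an arbitrary algebra $\Lambda$. We write $\uHom_\Lambda$
for homomorphisms modulo those which factor through projective modules.

\begin{lemma}\label{lem:tau}
Let $N,N',L$ be $\Lambda$-modules.
\begin{enumerate}[(i)]
\item $\pd_\Lambda N\leq1$ if and only if
$\Hom_\Lambda(D\Lambda,\tau N)=0$.
\item If $\pd_\Lambda N\leq1$, then $\tau$ induces an isomorphism
\[
 \uHom_\Lambda(N',N)\to\Hom_\Lambda(\tau N',\tau N).
\]
These isomorphisms are compatible with composition.
\item $\dim_K\tau^{-1}L\leq(\dim_K\Lambda)^2\dim_KL$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), see \cite[Section~IV.2]{ASS}. It is also shown there that $\tau$
is an equivalence from $\mod\Lambda$ modulo projectives to $\mod\Lambda$
modulo injectives. If $\pd_\Lambda N\leq1$, then by (i) a homomorphism to
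$\tau N$ which factors through an injective module is zero. This gives
(ii).

For (iii), let $Q_1\to Q_0$ be a minimal projective presentation of $DL$.
The module $Q_1$ has at most $\dim_KQ_0\leq\dim_K\Lambda\cdot\dim_KL$
indecomposable summands, and $\tau^{-1}L$ is a quotient of
$\Hom_{\Lambda^{\op}}(Q_1,\Lambda)$.
\end{proof}

\section{Families of modules over tame algebras}\label{sec:families}

We use the usual definition of tameness. An algebra $A$ is tame if, for
every $d$, there are finitely many $K[x]$-$A$-bimodules $N_1,\dots,N_s$,
free of rank $d$ over $K[x]$, such that all but finitely many isomorphism
classes of indecomposable $A$-modules of dimension $d$ contain a module
$K[x]/(x-\lambda)\otimes_{K[x]}N_k$ with $\lambda\in K$ and
$1\leq k\leq s$. It is well known that tameness is preserved by Morita
equivalence, and by passing to factor algebras and to the opposite algebra.

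A \emph{family} of $d$-dimensional $A$-modules over $K^N$ is a collection
$(X_t)_{t\in K^N}$ of module structures on $K^d$ whose structure
constants are polynomial functions of $t$. Tameness will be used only
through the following lemma.

\begin{lemma}\label{lem:count}
Let $A$ be tame, and let $(X_t)$ be a family of $d$-dimensional
$A$-modules over $K^N$. Assume that, for each $t$, the set
$\{t'\mid X_{t'}\cong X_t\}$ has dimension at most $e$. Then $N\leq e+d$.
\end{lemma}

\begin{proof}
A $d$-dimensional module has at most $d$ indecomposable summands. Taking
direct sums of the families and of the exceptional modules in the
definition of tameness, we obtain finitely many families $(Y_s)_{s\in K^r}$,
each with $r\leq d$, which together meet every isomorphism class of
$d$-dimensional modules. For each of these families, the set
\[
 \Sigma=\{(t,s)\in K^N\times K^r\mid X_t\cong Y_s\}
\]
is constructible, because it is the projection of a closed subset of
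$K^N\times K^r\times\GL_d(K)$. The fibres of $\Sigma\to K^r$ have
dimension at most $e$, so $\dim\Sigma\leq e+d$. The projections of these
finitely many sets $\Sigma$ cover $K^N$, and the claim follows.
\end{proof}

We will also apply the lemma of Harada and Sai (see
\cite[Section~IV.5]{ASS}).

\begin{lemma}\label{lem:HS}
A composition of $2^d-1$ non-isomorphisms between indecomposable modules
of dimension at most $d$ is zero.
\end{lemma}

\section{Socle elements of tame algebras}\label{sec:socle}

In this section we prove the Socle Theorem. We keep the following notation.

\begin{notation}\label{not:socle}
Let $A$ be a basic algebra with radical $J\neq0$, and let
$e_1,\dots,e_n$ be a complete set of primitive orthogonal idempotents. We
fix a non-zero element $w\in e_iJe_j$ with $Jw=0=wJ$. For suitable $i$
and $j$, such an element exists in the last non-zero power of $J$. Since
$A=J\oplus\bigoplus_kKe_k$, the subspace $Kw$ is an ideal of $A$. We put
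\[
 B=A/Kw,\qquad P=e_iA,\qquad V=\rad P=e_iJ,
\]
and identify $\mod B$ with the category of $A$-modules annihilated by $w$.
Then $V$ is a $B$-module containing $w$, and $V/Kw=\rad(e_iB)$.

For a $B$-module $Z$, evaluation at $w$ gives an exact sequence
\begin{equation}\label{eq:H}
 0\to\Hom_B(V/Kw,Z)\to\Hom_B(V,Z)\to H(Z)\to0 .
\end{equation}
Here $H(Z)$ is a subspace of $Z$. Every homomorphism $Z\to Z'$ maps
$H(Z)$ into $H(Z')$, and $H$ commutes with finite direct sums.
\end{notation}

We first turn subspaces of $H(Y)$ into $A$-modules.

\begin{lemma}\label{lem:subspace}
Assume that $A$ is tame, and let $Y$ be a $B$-module. Let
$u_1,\dots,u_m\colon K^N\to H(Y)$ be polynomial maps such that, for each
$t$, the vectors $u_1(t),\dots,u_m(t)$ form a basis of a subspace $U_t$.
Assume that, for each $t$, the set
\[
 \{t'\in K^N\mid U_{t'}=\varphi(U_t)
 \text{ for some automorphism }\varphi\text{ of }Y\}
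\]
has dimension at most $e$. Then $N\leq e+m+\dim_KY$.
\end{lemma}

\begin{proof}
Choose a linear section $\sigma$ of the evaluation map
$\Hom_B(V,Y)\to H(Y)$. Let $f_t\colon V^m\to Y$ be the homomorphism with
components $\sigma(u_1(t)),\dots,\sigma(u_m(t))$, and define
\[
 X_t=(Y\oplus P^m)/\{(-f_t(v),v)\mid v\in V^m\}.
\]
Let $x_k$ be the class of the generator $e_i$ of the $k$-th copy of $P$.
Since $P=Ke_i\oplus V$, we have
\[
 X_t=Y\oplus Kx_1\oplus\dots\oplus Kx_m
\]
as vector spaces, with $Y$ a submodule. The structure constants depend
polynomially on $t$. So $(X_t)$ is a family of $A$-modules of dimension
$m+\dim_KY$.

We have $Yw=0$ and $x_kw=u_k(t)$. As the vectors $u_k(t)$ are linearly
independent, it follows that
\[
 \{x\in X_t\mid xw=0\}=Y
 \qquad\text{and}\qquad
 X_tw=U_t .
\]
Therefore an isomorphism $X_t\to X_{t'}$ restricts to an automorphism of
$Y$ which carries $U_t$ onto $U_{t'}$. Now apply Lemma~\ref{lem:count}.
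\end{proof}

For a linear map $t\colon K^a\to K^b$, let $\Gamma(t)\subseteq K^{a+b}$
be its graph. The map $t\mapsto\Gamma(t)$ identifies $K^{ab}$ with an open
subset of a Grassmannian, and $\Gamma(t)$ has a basis depending
polynomially on $t$.

The first configuration to be excluded consists of five subspaces of a
vector space.

\begin{proposition}\label{prop:four}
Assume that $A$ is tame. Then $\dim_KH(Z)\leq4$ for every indecomposable
$B$-module $Z$.
\end{proposition}

\begin{proof}
Suppose that $\dim_KH(Z)\geq5$. The algebra $\End_B(Z)$ is local with
residue field $K$. Hence $H(Z)$ contains a chain of $\End_B(Z)$-submodules
\[
 0=H_0\subset H_1\subset\dots\subset H_5,\qquad \dim_KH_k=k,
\]
and an endomorphism of $Z$ acts on all factors $H_k/H_{k-1}$ by the same
scalar, namely its residue class. Choose $h_k\in H_k\setminus H_{k-1}$.

Let $r\geq1$ and $Y=Z\otimes_KK^{2r}$, so that $H(Y)=H(Z)\otimes_KK^{2r}$.
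For a tuple $t=(t_1,\dots,t_5)$ of linear maps $K^r\to K^r$, put
\[
 U_t=\bigoplus_{k=1}^5h_k\otimes\Gamma(t_k)\subseteq H(Y).
\]
This subspace has dimension $5r$. The image of
$U_t\cap(H_k\otimes K^{2r})$ in $(H_k/H_{k-1})\otimes K^{2r}\cong K^{2r}$
is $\Gamma(t_k)$.

Let $\varphi$ be an automorphism of $Y$, and let $g\in\GL_{2r}(K)$ be its
class modulo the radical of $\End_B(Y)$. Then $\varphi$ preserves the
subspaces $H_k\otimes K^{2r}$ and induces $g$ on each of the five factors.
So $\varphi(U_t)=U_{t'}$ implies that $\Gamma(t'_k)=g\Gamma(t_k)$ for all
$k$. For fixed $t$, such tuples $t'$ lie in a single orbit of
$\GL_{2r}(K)$ on a product of five Grassmannians. This orbit has dimension
at most $4r^2$. Lemma~\ref{lem:subspace} now gives
\[
 5r^2\leq4r^2+5r+2r\dim_KZ,
\]
which fails for large $r$.
\end{proof}

The second configuration consists of one subspace in a direct sum of five
vector spaces.

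\begin{proposition}\label{prop:finite}
Assume that $A$ is tame. Let $Z_1,\dots,Z_p$ be pairwise non-isomorphic
indecomposable $B$-modules of dimension at most $d$, with $H(Z_k)\neq0$
for all $k$. Then $p\leq4(2^d-1)$.
\end{proposition}

\begin{proof}
Let $Z=Z_1\oplus\dots\oplus Z_p$, let $R$ be the radical of $\End_B(Z)$,
and let $\varepsilon_k$ be the projection of $Z$ onto $Z_k$. Then
$\End_B(Z)/R\cong K^p$, and $R^{2^d-1}=0$ by Lemma~\ref{lem:HS}. Consider
the layers
\[
 L_s=R^sH(Z)/R^{s+1}H(Z),\qquad 0\leq s\leq2^d-2 .
\]
Since $\varepsilon_kH(Z)=H(Z_k)\neq0$, for each $k$ there is an $s$ with
$\varepsilon_kL_s\neq0$.

Suppose that $p>4(2^d-1)$. After renumbering, there is one layer $L_s$
with $\varepsilon_kL_s\neq0$ for $k=1,\dots,5$. Choose
$h_k\in\varepsilon_kR^sH(Z)$ with non-zero image in $L_s$. These five
images are linearly independent.

Let $r\geq1$ and $Y=Z\otimes_KK^r$. We identify $K^{5r}$ with the subspace
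$\bigoplus_{k=1}^5h_k\otimes K^r$ of $R^sH(Z)\otimes K^r\subseteq H(Y)$. It
maps injectively to $L_s\otimes K^r$. For a linear map
$t\colon K^{2r}\to K^{3r}$, put $U_t=\Gamma(t)\subseteq K^{5r}$.

An automorphism $\varphi$ of $Y$ has a class
$(g_1,\dots,g_p)\in\GL_r(K)^p$ modulo the radical of $\End_B(Y)$. It
induces the map $1\otimes g_k$ on $\varepsilon_kL_s\otimes K^r$. Passing
to $L_s\otimes K^r$, we see that $\varphi(U_t)=U_{t'}$ implies
\[
 \Gamma(t')=(g_1\oplus\dots\oplus g_5)\,\Gamma(t).
\]
For fixed $t$, such maps $t'$ lie in a single orbit of $\GL_r(K)^5$ on a
Grassmannian. This orbit has dimension at most $5r^2$.
Lemma~\ref{lem:subspace} gives
\[
 6r^2\leq5r^2+2r+r\dim_KZ,
\]
which again fails for large $r$.
\end{proof}

Propositions \ref{prop:four} and \ref{prop:finite} together prove the
Socle Theorem. The following example shows that $H$ may still be non-zero
on infinitely many indecomposable modules.

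\begin{example}
Let $A=K\langle x,y\rangle/(x^2,y^2,yx)$ and $w=xy$. The algebra $A$ is
special biserial, hence tame. We have $B=K[x,y]/(x,y)^2$ and
$V=xA\oplus yA$, and
\[
 H(Z)=\{zy\mid z\in Z,\ zx=0\}.
\]
So $H$ vanishes on the whole family $B/(y-\lambda x)B$, $\lambda\in K$.
On the other hand, for each $n\geq1$, it is one-dimensional on the
indecomposable $B$-module with top of dimension $n+1$ and socle of
dimension $n$.
\end{example}

\section{Enlargement of $3$-generators}\label{sec:enlarge}

Tameness plays no role in this section. Let $B$ be an algebra, $M$ a
$3$-generator of $\mod B$, and $\Lambda=\End_B(M)$. We use the notation
$\wt X$ of Section~\ref{sec:gen}, and $\tau$ denotes the
Auslander--Reiten translation of $\Lambda$. For $B$-modules $X,Y$, let
$\Hom_M(X,Y)$ be the quotient of $\Hom_B(X,Y)$ by the homomorphisms which
factor through $\add M$. By Lemmas \ref{lem:auslander} and \ref{lem:tau},
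we have
\begin{equation}\label{eq:ff}
 \Hom_M(X,Y)\cong\uHom_\Lambda(\wt X,\wt Y)
 \cong\Hom_\Lambda(\tau\wt X,\tau\wt Y).
\end{equation}

\begin{theorem}\label{th:enlarge}
Let $M$ be a $3$-generator of $\mod B$, and let $V$ be a $B$-module
satisfying the following conditions.
\begin{enumerate}[(a)]
\item There is a number $c$ such that $\dim_K\Hom_M(V,Z)\leq c$ for all
indecomposable $B$-modules $Z$.
\item For each $d$, there are only finitely many isomorphism classes of
indecomposable $B$-modules $Z$ with $\dim_KZ\leq d$ and
$\Hom_M(V,Z)\neq0$.
\end{enumerate}
Then there is a $3$-generator $M'$ of $\mod B$ such that $M\oplus V$ lies
in $\add M'$.
\end{theorem}

Let $\cG$ be the class of $B$-modules $G$ such that $\tau\wt G$ is a
quotient of a direct sum of copies of $\tau\wt V$. It is closed under
finite direct sums and direct summands. It contains $V$, and it contains
$\add M$ because $\tau\wt M=0$. We will show that $\cG=\add M'$ for a
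$3$-generator $M'$. The proof has three steps, of which the first two do
not use (a) and (b).

\begin{lemma}\label{lem:kernel}
Let $0\to N\xrightarrow{\iota}Y\xrightarrow{\pi}T\to0$ be an exact
sequence of $\Lambda$-modules with $\pd_\Lambda T\leq1$. If $\iota$
factors through a projective module, then $N$ is projective.
\end{lemma}

\begin{proof}
Let $q\colon Q\to Y$ be a projective cover. Then $\iota=q\iota'$ for some
$\iota'\colon N\to Q$. The kernel $Q'$ of the epimorphism $\pi q$ is
projective, since $\pd_\Lambda T\leq1$. The map $\iota'$ has image in $Q'$,
and $q$ maps $Q'$ into $\iota(N)$. So the identity of $N$ factors through
$Q'$.
\end{proof}

\begin{proposition}\label{prop:approx}
For every $B$-module $X$ there is an exact sequence
\[
 0\to M_1\to G\to X\to0
\]
in which $M_1$ lies in $\add M$ and $G\to X$ is a right
$\cG$-approximation.
\end{proposition}

\begin{proof}
(1) Let $L$ be the sum of the images of all homomorphisms
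$\tau\wt V\to\tau\wt X$. Since $\pd_\Lambda\wt X\leq1$, we have
$\Hom_\Lambda(D\Lambda,\tau\wt X)=0$, and hence
$\Hom_\Lambda(D\Lambda,L)=0$. In particular $L$ has no non-zero injective
summand. So $Y_0=\tau^{-1}L$ satisfies $\tau Y_0\cong L$, and
$\pd_\Lambda Y_0\leq1$ by Lemma~\ref{lem:tau}(i).

We identify $\tau Y_0$ with $L$. By Lemma~\ref{lem:tau}(ii), there is a
homomorphism $g\colon Y_0\to\wt X$ such that $\tau(g)$ is the inclusion of
$L$ in $\tau\wt X$. Let $q\colon Q\to\wt X$ be a projective cover, and put
$Y=Y_0\oplus Q$ and $\pi=(g,q)$. We obtain an exact sequence
\begin{equation}\label{eq:seq}
 0\to N\xrightarrow{\iota}Y\xrightarrow{\pi}\wt X\to0
\end{equation}
in which $\pd_\Lambda Y\leq1$, $\tau Y=L$, and $\tau(\pi)$ is the
inclusion of $L$.

(2) We claim that $N$ is projective. By Lemma~\ref{lem:tau}(ii), we have
$\tau(\pi)\tau(\iota)=\tau(\pi\iota)=0$. Since $\tau(\pi)$ is injective,
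$\tau(\iota)=0$. By the same lemma, $\iota$ factors through a projective
module. The claim now follows from Lemma~\ref{lem:kernel}.

(3) Put $M_1=N\otimes_\Lambda M$ and $G=Y\otimes_\Lambda M$. Then $M_1$
lies in $\add M$. Applying the exact functor $-\otimes_\Lambda M$ to
\eqref{eq:seq}, we obtain an exact sequence $0\to M_1\to G\to X\to0$. The
unit of the adjunction gives a commutative diagram with exact rows
\[
\begin{array}{ccccccccc}
0&\to&N&\to&Y&\to&\wt X&\to&0\\
&&\downarrow&&\downarrow&&\downarrow&&\\
0&\to&\wt{M_1}&\to&\wt G&\to&\wt X.&&
\end{array}
\]
The outer vertical maps are isomorphisms, so the middle one is an
isomorphism as well. We identify $\wt G$ with $Y$, and then $G\to X$
induces $\pi$. As $\tau\wt G=L$ is generated by $\tau\wt V$, the module
$G$ lies in $\cG$.

(4) It remains to check the approximation property. Let $Z\in\cG$, and let
$u\colon\wt Z\to\wt X$ be a homomorphism. Since $\tau\wt Z$ is generated by
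$\tau\wt V$, the image of $\tau(u)$ is contained in $L$. By
Lemma~\ref{lem:tau}(ii), there is $v\colon\wt Z\to Y$ with
$\tau(u)=\tau(\pi)\tau(v)$. Then $u-\pi v$ factors through a projective
module, and hence through the epimorphism $\pi$. So $u$ factors through
$\pi$. Since $X\mapsto\wt X$ is fully faithful, every homomorphism
$Z\to X$ factors through $G\to X$.
\end{proof}

\begin{lemma}\label{lem:Gfinite}
If $V$ satisfies \emph{(a)} and \emph{(b)}, then $\cG$ contains only
finitely many isomorphism classes of indecomposable modules.
\end{lemma}

\begin{proof}
Let $Z\in\cG$ be indecomposable and not in $\add M$. Then $\wt Z$ is
indecomposable and not projective, so $\tau\wt Z\neq0$ and
$\tau^{-1}\tau\wt Z\cong\wt Z$. Since $\tau\wt Z$ is generated by
$\tau\wt V$, it follows from \eqref{eq:ff} that $\Hom_M(V,Z)\neq0$.

By \eqref{eq:ff} and (a), the space $\Hom_\Lambda(\tau\wt V,\tau\wt Z)$ has
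dimension at most $c$. A basis of this space defines an epimorphism onto
$\tau\wt Z$ from a direct sum of at most $c$ copies of $\tau\wt V$. Using
$Z\cong\wt Z\otimes_\Lambda M$ and Lemma~\ref{lem:tau}(iii), we get
\[
 \dim_KZ\leq\dim_KM\cdot\dim_K\wt Z
 \leq c\,\dim_KM\cdot(\dim_K\Lambda)^2\cdot\dim_K\tau\wt V .
\]
This bound is independent of $Z$. By (b), there are only finitely many
such modules $Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:enlarge}]
By Lemma~\ref{lem:Gfinite}, we have $\cG=\add M'$ for some module $M'$.
Then $\add M'$ contains $M\oplus V$, so $M'$ is a generator-cogenerator.
The sequences in Proposition~\ref{prop:approx} are short $M'$-resolutions.
Hence $M'$ is a $3$-generator.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first show how a $3$-generator passes from $B=A/Kw$ to $A$. In
addition to Notation~\ref{not:socle}, we put
\[
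 E=D(Ae_j),\qquad W=E/\soc E\cong D(Je_j).
\]
Since $wJ=0$, the module $W$ is a $B$-module.

\begin{lemma}\label{lem:lift}
Let $N$ be a $3$-generator of $\mod B$ such that $\add N$ contains $V$ and
$W$. Then $M=N\oplus P\oplus E$ is a $3$-generator of $\mod A$.
\end{lemma}

\begin{proof}
We have $e_kA=e_kB$ for $k\neq i$, and $D(Ae_k)=D(Be_k)$ for $k\neq j$.
So $M$ is a generator-cogenerator in $\mod A$. It suffices to construct a
short $M$-resolution of each indecomposable $A$-module $X$ which is not
isomorphic to $E$.

Let $X'=\{x\in X\mid xw=0\}$. Since $Kw$ is an ideal, $X'$ is a submodule,
and it is the largest submodule of $X$ which lies in $\mod B$. It contains
$XJ$ and $X(1-e_i)$, so $X/X'$ is a direct sum of copies of the simple
module $P/V$. Choose a homomorphism $p\colon P^m\to X$ which induces an
isomorphism $P^m/V^m\to X/X'$. Then $p^{-1}(X')=V^m$.

Take a short $N$-resolution
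\[
 0\to N_1\to N_0\xrightarrow{q}X'\to0
\]
in $\mod B$, and consider the epimorphism
$\pi=(q,p)\colon N_0\oplus P^m\to X$.

We claim that $\pi$ is a right $\add M$-approximation. A homomorphism
$N\to X$ has image in $X'$, so it factors through $q$. A homomorphism
$P\to X$ factors through $\pi$, because $P$ is projective. A homomorphism
$E\to X$ is not injective, since otherwise it would split and give
$X\cong E$. Hence it vanishes on the simple socle of $E$, and factors
through $W$. As $W$ lies in $\add N$, it also factors through $q$. This
proves the claim.

Finally, $\Ker\pi$ is contained in $N_0\oplus V^m$. Since $V$ lies in
$\add N$, the restriction of $p$ to $V^m$ is of the form $qs$ for some
$s\colon V^m\to N_0$. Therefore
\[
 \Ker\pi=\{(u,v)\in N_0\oplus V^m\mid u+s(v)\in\Ker q\}
 \cong N_1\oplus V^m,
\]
and this module lies in $\add M$.
\end{proof}

We can now prove the Main Theorem. The statement is invariant under Morita
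equivalence, so we may assume that $A$ is basic. We use induction on
$\dim_KA$. If $A$ is semisimple, then $M=A$ has the required properties.

Otherwise, choose $w$ as in Notation~\ref{not:socle}. The algebra $B=A/Kw$
is basic and tame. By induction, there is a $3$-generator $N$ of $\mod B$
which satisfies (i) for $B$. In particular, $\add N$ contains
\[
 \rad(e_iB)=V/Kw
 \qquad\text{and}\qquad
 D(Be_j)/\soc D(Be_j)\cong D(Je_j/Kw).
\]

\smallskip
(1) We add $V$. Let $Z$ be a $B$-module. A homomorphism $V\to Z$ which
vanishes on $w$ factors through $V/Kw$, and hence through $\add N$. By
\eqref{eq:H}, it follows that $\Hom_N(V,Z)$ is a quotient of $H(Z)$. The
Socle Theorem therefore shows that $N$ and $V$ satisfy the conditions of
Theorem~\ref{th:enlarge}, with $c=4$. We obtain a $3$-generator $N'$ of
$\mod B$ such that $N\oplus V$ lies in $\add N'$.

\smallskip
(2) We add $W$. The algebra $A^{\op}$ is basic and tame, and
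Notation~\ref{not:socle} applies to it with the same element $w$, with
$i$ and $j$ interchanged. The module $Je_j$ then takes the place of $V$.
Moreover, $DN'$ is a $3$-generator of $\mod B^{\op}$, and $\add DN'$
contains $Je_j/Kw$. The argument of (1) thus gives a $3$-generator of
$\mod B^{\op}$ whose additive closure contains $DN'\oplus Je_j$. Its dual
$N''$ is a $3$-generator of $\mod B$, and $\add N''$ contains
$N\oplus V\oplus W$.

\smallskip
(3) By Lemma~\ref{lem:lift}, the module $M=N''\oplus P\oplus E$ is a
$3$-generator of $\mod A$. This is statement (ii). For (i), note that
$\add M$ contains $P$, $\rad P=V$, $E$ and $E/\soc E=W$. The remaining
indecomposable projective $A$-modules are projective $B$-modules, so they
and their radicals lie in $\add N$. In the same way, $\add N$ contains the
remaining indecomposable injective $A$-modules and their quotients by the
socle.

\smallskip
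This completes the induction and the proof of the Main Theorem.

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:1}]
A representation-infinite algebra has representation dimension at least
three \cite{Au}, and the Main Theorem gives the opposite inequality.
Algebras of generalized quaternion type are tame and
representation-infinite by definition. For the blocks in question, see
\cite{E}.
\end{proof}

Part (i) of Corollary~\ref{cor:2} follows from the theorem of Igusa and
Todorov \cite{IT} quoted in the introduction, applied to the tame algebras
$A$ and $A^{\op}$.

Part (ii) follows from the next proposition. The Auslander--Reiten
conjecture for Igusa--Todorov algebras, a class containing the algebras of
representation dimension at most three, is the subject of the recent
preprint \cite{Z}. We therefore claim no priority for the proposition, and
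include a proof for completeness.

\begin{proposition}\label{prop:AR}
Assume that $\mod A$ has a $3$-generator $M$. Then every module $X$ with
$\Ext_A^n(X,X\oplus A)=0$ for all $n\geq1$ is projective.
\end{proposition}

\begin{proof}
We abbreviate $\dim_K\Hom_A(Y,Z)$ to $[Y,Z]$. For each module $Y$, fix a
short $M$-resolution $0\to M_1\to M_0\to Y\to0$. Let
$F(Y,Z)\subseteq\Ext_A^1(Y,Z)$ be the image of the connecting map from
$\Hom_A(M_1,Z)$, and put
\[
 \langle Y,Z\rangle=[Y,Z]-\dim_KF(Y,Z)=[M_0,Z]-[M_1,Z].
\]
The second expression shows that the functions $\langle Y,-\rangle$ span a
finite-dimensional space over $\mathbb Q$.

Let $0\to X_{a+1}\to P_a\to X_a\to0$, for $a\geq0$, be the short exact
sequences of a minimal projective resolution of $X_0=X$. By dimension
shifting, $\Ext^1_A(X_a,A)=0$, and
\begin{equation}\label{eq:van}
 \Ext^1_A(X_a,X_b)\cong\Ext_A^{a+1-b}(X,X)=0\qquad\text{for }b\leq a .
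\end{equation}
Consider the infinite matrix with entries
\[
 c_{ab}=\langle X_a,X_{b+1}\rangle-\langle X_a,P_b\rangle
 +\langle X_a,X_b\rangle .
\]
It has finite rank. Applying $\Hom_A(X_a,-)$ to the $b$-th sequence, and
using $\Ext_A^1(X_a,P_b)=0$, we find that
\[
 c_{ab}=\dim_K\Ext_A^1(X_a,X_{b+1})-\dim_KF(X_a,X_{b+1})
 -\dim_KF(X_a,X_b).
\]
By \eqref{eq:van}, $c_{ab}=0$ for $b<a$. A triangular matrix of finite rank
has only finitely many non-zero diagonal entries. Hence, using
\eqref{eq:van} again,
\[
 F(X_a,X_{a+1})=\Ext_A^1(X_a,X_{a+1})\qquad\text{for all large }a .
\]

For such $a$, the sequence $0\to X_{a+1}\to P_a\to X_a\to0$ is a pushout of
a short $M$-resolution, so it remains exact under $\Hom_A(M,-)$. By
Lemma~\ref{lem:auslander}(ii), the module $\Hom_A(M,X_{a+1})$ is then
projective over $\End_A(M)$. This means that $X_{a+1}$ lies in $\add M$.

Consequently only finitely many categories $\add X_a$ occur, and
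$\add X_{a+1}=\add X_b$ for some $b\leq a$. Now \eqref{eq:van} gives
$\Ext_A^1(X_a,X_{a+1})=0$, so $X_a$ is projective. Thus $X$ has finite
projective dimension. Since $\Ext^n_A(X,A)=0$ for all $n\geq1$, this
dimension is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3}]
Let $M$ be a $3$-generator of $\mod A$. A short $M$-resolution of a module
$X$ gives a triangle $M_1\to M_0\to X\to M_1[1]$ in $\umod A$. So every
object is the cone of a morphism in $\add M$, and $\umod A$ has dimension
at most one. By a theorem of Yoshiwaki \cite{Y}, a self-injective algebra
over an algebraically closed field whose stable category has dimension
zero is representation-finite. Hence the dimension equals one.
\end{proof}

\end{document}
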